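\documentclass[11pt,intlimits]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\te}{\theta}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\Om}{\Omega}
\newcommand{\lap}{\Delta}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\rs}{\rho_*}
\newcommand{\closure}[1]{\overline{#1}}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Concave flames vanish at round points]
{Concave solutions of the combustion free-boundary problem in the plane vanish at round points}
\author{Claude}
\date{Autonomous unpublished manuscript}

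\begin{abstract}
We determine how solutions of $f_t=\lap f$ with the boundary conditions $f=0$ and $|Df|=1$ disappear in two space dimensions. Every concave solution with bounded support shrinks to a point and, after rescaling, converges smoothly to the radial self-similar solution of Caffarelli and V\'azquez. No symmetry or smallness is assumed. It follows that the radial profile is the only self-similar profile supported on a bounded convex planar domain.
\end{abstract}

\maketitle

\section{Introduction}\label{s-introduction}
Let $f_0\ge0$ be a function on $\R^n$ whose positive set $\Om_0$ is bounded. We are concerned with non-negative solutions of the flame propagation problem
\begin{equation}\label{P}\tag{P}
\begin{cases}
f_t=\lap f &\text{in $\{f>0\}$}\\
f=0\text{ and }|Df|=1 &\text{on $\partial\{f>0\}\cap\{0<t<T\}$}\\
f(\cdot,0)=f_0.
\end{cases}
\end{equation}
The time-section $\Om_t=\{f(\cdot,t)>0\}$ is the unburnt zone. It is used up at a finite time $T$, and we ask what it looks like just before that time.

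The natural candidates are the solutions $\sqrt{T-t}\,F(\x/\sqrt{T-t})$. Their profiles satisfy
\begin{equation}\label{S}\tag{S}
\lap F-\tfrac12\,\y\cdot DF+\tfrac12F=0\ \text{ in }\Om=\{F>0\},\qquad |DF|=1\ \text{ on }\partial\Om.
\end{equation}
Caffarelli and V\'azquez \cite{CV}, who began the mathematical study of \eqref{P}, found that exactly one radial profile $F_*$ is supported on a ball $B_R$.

Galaktionov, Hulshof and V\'azquez \cite{GHV} proved convergence to $F_*$ for radial solutions supported on a ball, and in one dimension. Brauner, Hulshof and Lunardi \cite{BHL} proved that $F_*$ is stable. Abrams and Choi \cite{AC} obtained convergence for small perturbations of radial data that have a small angular period. For concave data, Daskalopoulos and Lee \cite{DL} and Petrosyan \cite{Pe1,Pe2} showed that the solution stays concave and classical until it vanishes, and To \cite{To} extended this to the $p$-Laplacian with $p>2$. These results on concave data leave the final shape undetermined.

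Recently Liu, Munoz and Zhao \cite{LMZ} showed that blow-up limits solve \eqref{S} if one assumes the Type I bound $|D^2f|\le C/\sqrt{T-t}$. They proved that $F_*$ is isolated among profiles, and they posed the problem of whether it is the only one with bounded convex support. As they point out, neither moving planes nor Huisken's argument for the mean curvature flow \cite{Hu} seems to apply.

We settle the evolution problem and the rigidity problem in the plane. The first result is the counterpart for \eqref{P} of the theorem of Gage and Hamilton \cite{GH} on convex curves.

\begin{theorem}\label{main}
Let $n=2$ and let $f$ be a concave solution of \eqref{P} with bounded support and vanishing time $T$. Then there is a point $\x_0$ such that, as $t\to T$,
\[
\frac{\Om_t-\x_0}{\sqrt{T-t}}\to B_R
\qquad\text{and}\qquad
\frac{f(\x_0+\sqrt{T-t}\,\y,t)}{\sqrt{T-t}}\to F_*(\y).
\]
The convergence is smooth up to the free-boundary, and its rate is a positive power of $T-t$.
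\end{theorem}

In particular the Type I bound holds for all such solutions.

\begin{theorem}\label{rigidity}
Let $F$ be a solution of \eqref{S}, smooth up to the boundary, whose positive set is a smooth, bounded and convex domain in $\R^2$. Then $F=F_*$.
\end{theorem}

Our proof uses both the dimension and the linearity of the heat equation. The cases $n\ge3$ and $p\ne2$ remain open.

The main tool is a map $c:\closure\Om\to\R^2$, built from $D^2F$, which measures the eccentricity of a profile at each point. It records which member of an explicit family of solutions of the linear equation in \eqref{S} has the same Hessian as $F$ there. Comparison with an osculating family goes back to Hopf, and was developed by G\'alvez and Mira \cite{GM} and, for over-determined problems, by Mira \cite{Mi}. Their index argument needs a family compatible with the boundary condition, which ours is not. We apply the maximum principle to $c$ instead. This shows that the support of a non-radial profile has smaller Gaussian measure than $B_R$. A deformation of the initial data, together with the monotonicity formula of Weiss \cite{We}, then shows that such a profile cannot occur.

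Sections \ref{s-statement} and \ref{s-comparison} contain the definitions and basic properties of concave solutions. In section \ref{s-blowup} we show that each blow-up limit is a profile supported on a bounded set or on a strip. Section \ref{s-gradient} gives a gradient estimate for profiles, and deduces that a support of large measure cannot be thin on one side of the origin. The map $c$ is studied in section \ref{s-eccentricity}. In section \ref{s-uniqueness} we use it to prove that the support of a non-radial profile is thin on one side. The strip is excluded in section \ref{s-strip}, and the stability of $F_*$ is recalled in section \ref{s-stability}. The two theorems are proved in the last section.

\section{Definition of Solution}\label{s-statement}
From now on $n=2$. A \emph{concave solution} is a solution of \eqref{P} with the following properties for $0<t<T$. The set $\Om_t$ is non-empty, bounded and convex, and $f(\cdot,t)$ is concave on it. The free-boundary is smooth, and $f$ is smooth up to it. Finally, $f\to0$ as $t\to T$. Such a solution satisfies $|Df|\le1$ and $f_t\le0$.

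We use the following existence result \cite{DL}; see also \cite{Pe1,Pe2}, and \cite[Sections 3--8]{To}, where the regularized operator is the Laplacian if $p=2$. \emph{If $\Om_0$ is smooth, bounded and convex, $f_0\in C^\infty(\closure{\Om_0})$, $D^2f_0<0$ on $\closure{\Om_0}$, and $f_0=0$, $|Df_0|=1$ on $\partial\Om_0$, then \eqref{P} has a concave solution.}

Let $\LL=\lap-\frac12\y\cdot D$. This operator is symmetric for the Gaussian probability measure
\[
d\ga=(4\pi)^{-1}e^{-|\y|^2/4}\,d\y=d\ga_1(y_1)\,d\ga_1(y_2).
\]
Note that $\ga_1$ has variance $2$. Given $\x_0\in\bigcap_t\closure{\Om_t}$, put
\[
F(\y,\tau)=\frac{f(\x_0+\sqrt{T-t}\,\y,t)}{\sqrt{T-t}},\qquad \tau=-\log(T-t).
\]
Then $F_\tau=\LL F+\frac12F$ in the positive set $\widetilde\Om_\tau$. By a \emph{profile} we mean a non-zero bounded solution of \eqref{S} which is smooth up to the boundary and concave on its convex positive set. It is \emph{compact} if that set is bounded.

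Throughout we write
\[
\xi=-DF,\qquad h=-D^2F,\qquad W=\tr h.
\]
On the free-boundary, $\nu$ is the outward unit normal, $\e$ is the unit tangent, $\ka$ is the curvature, and $\ka_0=h_{\nu\nu}$. There $\xi=\nu$. Differentiating this along the boundary gives
\begin{equation}\label{bc1}
h_{\nu\e}=0,\qquad h_{\e\e}=\ka,\qquad W=\ka_0+\ka .
\end{equation}
Differentiating $h_{\nu\e}=0$ along the boundary, and $|Df|=1$ in time along the normal motion, gives
\begin{equation}\label{bc2}
(\partial_\nu h)_{\e\e}=\ka(\ka_0-\ka),\qquad W_\nu=\ka_0W.
\end{equation}

The radial profile is a multiple of the Kummer series
\[
1-\frac X2-\frac{X^2}{16}-\frac{X^3}{96}-\frac{5X^4}{3072}-\cdots,\qquad X=\frac{|\y|^2}4 .
\]
The five terms shown have a negative sum at $X=1.585$. At $X=1.57$ their sum exceeds $0.01$, and the remainder is less than $0.003$ in size. Hence
\begin{equation}\label{radius}
6.28<R^2<6.34,\qquad \ga(B_R)=1-e^{-R^2/4}>0.79 .
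\end{equation}

\section{Strict Concavity and Comparison Principle}\label{s-comparison}
Here we collect three properties of concave solutions.

\begin{lemma}\label{strict}
For a concave solution, $h$ is positive definite up to the free-boundary. The same holds for a compact profile.
\end{lemma}

\begin{proof}
The entries of $h$ solve $h_\tau=\LL h-\frac12h$. By \eqref{bc2}, the Strong Maximum Principle and Hopf's Lemma, $W>0$. The entries of $h/W$ are then annihilated by
\[
\PP=\partial_\tau-\LL-2D\log W\cdot D .
\]
Let $m\le\frac12$ be the smaller eigenvalue of $h/W$, and let $J=\det(h/W)=m(1-m)$. At a given point choose axes in which $h/W=\operatorname{diag}(1-m,m)$, and put $m_i=\partial_i(h_{22}/W)$ and $\omega_i=\partial_i(h_{12}/W)$. Then
\begin{equation}\label{J}
\partial_iJ=(1-2m)m_i,\qquad \PP J=2\sum_i(m_i^2+\omega_i^2)\ge0 .
\end{equation}
On the free-boundary, with $\mu=\ka/W$, we obtain from \eqref{bc1} and \eqref{bc2}
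\begin{equation}\label{J-boundary}
J=\mu(1-\mu),\qquad J_\nu=-(1-2\mu)\mu^2W.
\end{equation}
Thus $J_\nu\ge0$ at a boundary zero of $J$. So if $J$ vanishes at one point, it vanishes identically at that time. This is impossible, since $\xi$ maps the positive set onto the unit disk. A compact profile generates a concave solution, so the second statement follows.
\end{proof}

It follows that the Legendre transform
\[
V(\xi,t)=\max_{\x\in\closure{\Om_t}}\big(f(\x,t)+\x\cdot\xi\big),\qquad|\xi|\le1,
\]
is smooth, has $D^2V>0$, and solves a problem on a fixed domain:
\begin{equation}\label{legendre}
V_t=-\tr\,(D^2V)^{-1}\ \text{ in }B_1,\qquad \xi\cdot DV=V\ \text{ on }\partial B_1 .
\end{equation}
Conversely, any smooth function on $\closure{B_1}$ with positive definite Hessian which satisfies this linear boundary condition is the transform of initial data covered by the existence result. We denote the transform of $F_*$ by $V_*$.

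\begin{lemma}\label{comparison}
Two concave solutions which are ordered at one time remain ordered. If $f(\x,t)=H>0$, then $f(\x,t')>0$ for $t\le t'<t+H^2/R^2$.
\end{lemma}

\begin{proof}
Solutions are ordered exactly when their transforms are, and \eqref{legendre} is a parabolic problem with an oblique boundary condition. For the second statement, $f(\cdot,t)$ lies above the cone of height $H$ and slope $1$ centered at $\x$. That cone lies above the radial self-similar solution of radius $H$.
\end{proof}

The next lemma is a local form of \cite[Lemma 6.1]{To}.

\begin{lemma}\label{regularity}
Suppose that $f(\cdot,t_0)\ge\de$ on $B_\de(\x_1)$, where $t_0\ge\de^2$. Then in $B_K(\x_1)$ at time $t_0$, the derivatives of order $k$ of $f$ and of the free-boundary are bounded in terms of $\de$, $K$ and $k$.
\end{lemma}

\begin{proof}
The hypothesis also holds at earlier times. If $\x\in\Om_t$ and $t\le t_0$, then $f\ge\de/2$ at the midpoint of $\x$ and $\x_1$. By Lemma \ref{comparison} this midpoint stays in the positive set for a time $\de^2/4R^2$. So the part of the free-boundary under consideration stays at a bounded distance from $\x_1$ during a definite time interval before $t_0$.

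Near that part, concavity bounds from below the derivative of $f$ in the direction of $\x_1$. We take $f$ as an independent variable in place of this direction. As in \cite{To}, we get a uniformly parabolic quasilinear equation with a uniformly oblique boundary condition, for a function with bounded gradient. The local estimates for such problems \cite{Li} apply. Away from the free-boundary we use interior estimates for the heat equation.
\end{proof}

\section{Blow-up Limits}\label{s-blowup}
In this section we find the possible limits of $F$ as $\tau\to\infty$. The energy of Weiss \cite{We} and its derivative are
\begin{equation}\label{weiss}
\Theta(\tau)=\int_{\widetilde\Om_\tau}\Big(|DF|^2+1-\frac{F^2}2\Big)d\ga,\qquad
\Theta'(\tau)=-2\int_{\widetilde\Om_\tau}F_\tau^2\,d\ga .
\end{equation}

\begin{lemma}\label{blowup}
Every sequence $\tau_j\to\infty$ has a subsequence along which $F(\cdot,\tau_j+\cdot)$ converges to a profile, smoothly up to the free-boundary on compact sets. The positive set $\Om$ of this profile satisfies $\ga(\Om)=\lim_{\tau\to\infty}\Theta(\tau)$.
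\end{lemma}

\begin{proof}
Lemma \ref{comparison} gives $F\le R$. It also gives an $\ep>0$ such that $\widetilde\Om_\tau$ is never contained in $B_\ep$. Otherwise $f$ would lie below a radial solution that vanishes before $T$.

We claim that $I(\tau)=\int F\,d\ga$ is bounded away from zero. We have $I'=\frac12I-\Pi$, where $\Pi(\tau)$ is the Gaussian perimeter of $\widetilde\Om_\tau$. If the claim fails, there are $\tau_j\to\infty$ with $I(\tau_j)\to0$ and $I(\tau_j)\le I(\tau_j-1)$. Since $I(\tau_j+1)>0$, there are $\tau_j'\in[\tau_j,\tau_j+1]$ with $\Pi(\tau_j')\to0$. The convex sets $\widetilde\Om_{\tau'_j}$ have the origin in their closures and do not lie in $B_\ep$, so they exhaust the plane.

Since $\Om_t$ decreases, $\widetilde\Om_\tau\supset B_{K_j}$ for $\tau\in[\tau_j-1,\tau_j]$, where $K_j\to\infty$. By concavity, for these $\tau$ we have $F\le F(0,\tau)(1+|\y|/K_j)$, and $|DF|/F\to0$ locally uniformly. Hence $I(\tau)=(1+o(1))F(0,\tau)$. For a fixed cut-off function $\chi$, the equation gives
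\[
\frac d{d\tau}\int\chi F\,d\ga=\Big(\frac12+o(1)\Big)\int\chi F\,d\ga .
\]
Therefore $I(\tau_j)/I(\tau_j-1)\to e^{1/2}$, a contradiction.

By the claim and $|DF|\le1$, the function $F(\cdot,\tau)$ is bounded from below on a disk of fixed radius at a bounded distance from the origin. Lemma \ref{regularity} gives a non-zero limit. It does not depend on $\tau$, by \eqref{weiss}. Finally, a profile satisfies $\int|DF|^2d\ga=\frac12\int F^2d\ga$, so its energy is $\ga(\Om)$.
\end{proof}

For a profile, equation \eqref{S} and its derivatives read
\begin{equation}\label{identities}
2W=F+\y\cdot\xi,\qquad DW=\tfrac12h\y,\qquad \LL\xi=0,\qquad \LL W=\tfrac12W.
\end{equation}

\begin{lemma}\label{noncompact}
A profile which is not compact is, after a rotation, an even function of $y_1$ supported on a strip $|y_1|\le R_1$. Here $R_1<2$ is an absolute constant and $W=\frac12R_1e^{(y_1^2-R_1^2)/4}$.
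\end{lemma}

\begin{proof}
The set $\Om$ contains a ray, say in the direction of the positive $y_2$-axis. By concavity $\xi_2\le0$. Both $W$ and $\xi_2$ satisfy the boundary condition $\phi_\nu=\ka_0\phi$. By \eqref{identities} they grow at most polynomially, together with their gradients. Green's formula gives $\int_\Om W\xi_2\,d\ga=0$. Since $W>0$ in $\Om$, we get $\xi_2=0$.

So $F$ depends only on $y_1$, and the same argument shows that $y_1$ ranges over a bounded interval. Evenness is known in this case (see \cite{GHV,LMZ}), and can be seen as follows. The one-dimensional Legendre transform solves $V''=2/V$, so it is symmetric about its minimum point. If that point were negative, $\phi(s)=V(s)-V(-s)$ would be positive and strictly concave on $(0,1]$. This contradicts $\phi(0)=0$ and $\phi'(1)=\phi(1)$. A positive minimum point is excluded in the same way.

Thus $F$ is a multiple of $1-y_1^2/4-y_1^4/96-\cdots$, whose zero is less than $2$. The formula for $W$ follows from \eqref{identities}.
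\end{proof}

\section{Gradient Estimate}\label{s-gradient}
In sections \ref{s-gradient} to \ref{s-uniqueness}, $F$ is a compact profile with positive set $\Om$. Since $\y\cdot\nu=2W>0$ on $\partial\Om$, the origin lies in $\Om$. We start with an estimate in the spirit of Weinberger \cite{Wb}.

\begin{lemma}\label{gradient}
We have $\frac23|DF|^3+FW\le\frac23$ in $\Om$. Consequently $F^2\le\frac43$ in $\Om$, and $\ka\le\ka_0$ on $\partial\Om$.
\end{lemma}

\begin{proof}
Let $s=|\xi|\le1$ and $P=\frac23s^3+FW$. Then $P=\frac23$ on $\partial\Om$. Suppose that $P$ has a larger maximum inside. There $DP=0$, which means
\begin{equation}\label{critical}
hX=W\xi,\qquad\text{where } X=2s\xi+\tfrac12F\y .
\end{equation}

If $s=0$, the point is the origin. The Taylor series of $2FW=(1-\frac12\y\cdot D)F^2$ has no quadratic term. Therefore
\[
P(\y)+P(-\y)-2P(0)=\tfrac43|h(0)\y|^3+O(|\y|^4),
\]
which is positive for small $\y\neq0$. So $s>0$.

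Let $\eta=h(\xi,\xi)/(s^2W)$. The scalar product of \eqref{critical} with $\xi$ gives $F\,\xi\cdot DW=Ws^2(1-2s\eta)$. Also
\[
0\ge\LL P=2s|h|^2+\frac2s|h\xi|^2-2\,\xi\cdot DW
\ge2sW^2\big(2\eta^2+(1-\eta)^2\big)-2\,\xi\cdot DW .
\]
Since $2\eta^2+(1-\eta)^2\ge\frac23$, we find
\begin{equation}\label{P1}
\tfrac23FW\le s(1-2s\eta).
\end{equation}
The inequality $h(\xi,X)^2\le h(\xi,\xi)h(X,X)$, with \eqref{critical} and \eqref{identities}, gives $s^2\le\eta(2s^3+FW)$. Together with \eqref{P1} this yields $\eta\ge\frac23s$. Insert this and $FW>\frac23(1-s^3)$ into \eqref{P1}. We get $8s^3-9s+4<0$, which is false for all $s\ge0$.

For the consequences, $W=F/2$ at the maximum point of $F$, and $0\le P_\nu=\ka_0-\ka$ on $\partial\Om$.
\end{proof}

\begin{lemma}\label{center}
Suppose that, after a rotation, $\Om\subset\{y_1\le\varphi(y_2)\}$ with $\int\varphi^+d\ga_1\le1.527$. Then $\ga(\Om)<0.79$.
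\end{lemma}

\begin{proof}
Write $\divg_\ga X=\divg X-\frac12\y\cdot X$, so that $\divg_\ga\xi=F/2$. Apply the divergence theorem to the fields
\[
2\xi_1\xi-(1+|\xi|^2)\e_1,\qquad y_1F\xi,\qquad F^2\e_1 .
\]
None of them has any flux through $\partial\Om$. Hence the three functions
\[
F\xi_1+\tfrac12y_1(1+|\xi|^2),\qquad F\xi_1-y_1|\xi|^2+\tfrac12y_1F^2,\qquad 2F\xi_1+\tfrac12y_1F^2
\]
have zero integral over $\Om$ with respect to $\ga$. Eliminating $\xi$,
\[
\int_\Om\Big(1-\frac{F^2}4\Big)y_1\,d\ga=0 .
\]
By Lemma \ref{gradient} the weight lies between $\frac23$ and $1$.

Let $X=y_1/\sqrt2$, and let $\phi$ and $\Phi$ be the standard normal density and distribution function. We obtain
\[
\ga(\Om)\le\int_\Om\big(1+X^+-\tfrac23X^-\big)d\ga\le\int H\Big(\frac{\varphi^+}{\sqrt2}\Big)d\ga_1,
\]
where, for $A\ge0$,
\begin{align*}
H(A)&=\int_{-3/2}^A\big(1+X^+-\tfrac23X^-\big)\phi(X)\,dX\\
&=\Phi(A)-\Phi(-\tfrac32)-\phi(A)+\tfrac13\phi(0)+\tfrac23\phi(\tfrac32).
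\end{align*}
To five places, $\Phi(1.08)=0.85993$, $\Phi(-1.5)=0.06681$, $\phi(0)=0.39894$, $\phi(1.08)=0.22265$ and $\phi(1.5)=0.12952$. So $H(1.08)<0.7899$.

Since $H''=(1-A-A^2)\phi$, the function $H$ is convex up to $A=(\sqrt5-1)/2$ and concave afterwards. Its tangent line at $1.08$ has a value above $0.28$ at $A=0$, while $H(0)<0.26$. So $H$ lies below this line on $[0,\infty)$. As $1.527<1.08\sqrt2$, we conclude that $\ga(\Om)\le H(1.08)$.
\end{proof}

\section{Maximum Principle for the Eccentricity}\label{s-eccentricity}
Superposing one-dimensional solutions of $\LL F+\frac12F=0$ produces solutions for which
\begin{equation}\label{model}
h=\frac1{2\pi}\int_{S^1}\omega\otimes\omega\,\exp\Big(\al+c\cdot\omega^2+\frac{(\y\cdot\omega)^2}4\Big)d\omega .
\end{equation}
Here $\al\in\R$ and $c\in\mathbb C$. We identify $\R^2$ with $\mathbb C$, write $z=y_1+iy_2$, and keep the dot for the real scalar product. The radial profile has $c=0$, and the strips appear as $|c|\to\infty$. For a general profile we shall let \eqref{model} define $\al$ and $c$ as functions of the point.

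Let $I_0$ and $I_1$ be the modified Bessel functions and $j=I_1/I_0$. We use the standard facts that $j$ increases from $0$ to $1$ on $[0,\infty)$, and that
\begin{equation}\label{bessel}
j'+\frac jx=1-j^2,\qquad 0<j'\le\frac jx\le\frac12 .
\end{equation}
The gradient of $\mathcal A(\zeta)=\log I_0(|\zeta|)$ is thus a diffeomorphism from $\mathbb C$ onto the unit disk. Its Hessian $\Sigma$ has the radial eigenvalue $j'(|\zeta|)$ and the angular eigenvalue $j(|\zeta|)/|\zeta|$. By Lemma \ref{strict}, the function
\[
\Psi=\frac{h_{11}-h_{22}+2ih_{12}}W
\]
satisfies $|\Psi|<1$ on $\closure\Om$. Define smooth functions $\zeta$, $c$ and $\al$ on $\closure\Om$ by
\[
\nabla\mathcal A(\zeta)=\Psi,\qquad c=\zeta-\frac{z^2}8,\qquad \al=\log W-\frac{|z|^2}8-\mathcal A(\zeta).
\]

\begin{lemma}\label{interior}
There is a complex function $U$ such that
\begin{equation}\label{structure}
\Sigma\,dc=U\,d\bar z,\qquad d\al=-\Psi\cdot dc .
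\end{equation}
If $\la<4$ and $c$ is not constant, then $N=|c|^2+\la\al$ attains its maximum only on $\partial\Om$, and $N_\nu>0$ at each maximum point.
\end{lemma}

\begin{proof}
The symmetry of $D^3F$ gives $(W\Psi)_z=W_{\bar z}$. By \eqref{identities},
\begin{equation}\label{logW}
(\log W)_{\bar z}=\tfrac18(z+\Psi\bar z).
\end{equation}
Hence
\[
\Psi_z=(\log W)_{\bar z}-\Psi(\log W)_z=\tfrac18z(1-|\Psi|^2).
\]
By \eqref{bessel}, $\tr\Sigma=1-|\Psi|^2$. So the last expression is also the coefficient of $dz$ in $\Sigma\,d(z^2/8)$. Since $d\Psi=\Sigma\,dc+\Sigma\,d(z^2/8)$, the first formula in \eqref{structure} follows. Equation \eqref{logW} says that $d\log W=d|z|^2/8+\Psi\cdot d(z^2/8)$, which gives the second.

We have $\Sigma\,\partial_1c=U$ and $\Sigma\,\partial_2c=-iU$. Equality of the mixed derivatives of $c$ gives $\partial_1U-i\partial_2U=O(|U|)$, and therefore $|\lap c|\le C|U|$. Moreover $\sum_i\partial_i(z^2)\cdot\Sigma\,\partial_ic=0$. Put $p=\Sigma^{-1}(2c-\la\Psi)$. Then $dN=p\cdot(U\,d\bar z)$, so $|DN|=|p||U|$, and
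\[
\lap N=\sum_i(2-\la\Sigma)\partial_ic\cdot\partial_ic+\Sigma p\cdot\lap c
\ge\Big(2-\frac{\la^+}2\Big)|Dc|^2-C|DN| .
\]
If $N$ is constant, so is $c$. Otherwise the Strong Maximum Principle and Hopf's Lemma apply.
\end{proof}

We now compute on the boundary. Parametrize $\partial\Om$ by $\nu=e^{i\te}$, and let primes denote derivatives in $\te$. With $v=\y\cdot\nu$ we have $z=(v+iv')e^{i\te}$ and $v''+v=1/\ka$. Set
\[
a=\frac{v^2}8,\qquad b=\frac{|\y|^2}8,\qquad \rho=\frac v{8\ka},\qquad \rs=\frac{R^2}8 .
\]
By \eqref{radius}, $0.785<\rs<0.7925$. Since $W=v/2$, Lemma \ref{gradient} and the definitions give
\begin{equation}\label{curve}
\rho\ge\tfrac12,\qquad 8(b-a)=v'^2,\qquad ab'=\rho a' .
\end{equation}
By \eqref{bc1}, $\Psi=(1-\frac1{2\rho})e^{2i\te}$. So $\zeta=xe^{2i\te}$, where $x=x(\te)\ge0$ is determined by
\[
\rho=\varrho(x),\qquad \varrho:=\frac1{2(1-j)} .
\]
It follows that
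\begin{equation}\label{c-boundary}
c=e^{2i\te}(x+b-2a-ia'),\qquad c'=e^{2i\te}\big(x'+b'+2i(x-\rho)\big).
\end{equation}

\begin{lemma}\label{riccati}
The function $\de(x)=x-\varrho(x)$ has the sign of $x-\rs$, and its derivative at $\rs$ is $\frac12$. For $x\ge\rs$,
\[
\de(x)\ge\frac14\cdot\frac{x-\rs}{x-1/4}.
\]
\end{lemma}

\begin{proof}
For $F_*$ we have $c=0$, so $x=\rho=\rs$ on its boundary. Thus $\de(\rs)=0$. By \eqref{bessel},
\[
\frac{d\de}{dx}=\frac12-\frac{2\varrho-1}x\,\de .
\]
The derivative is $\frac12$ at every zero, which proves the first assertion. For $x>\rs$ the derivative is at least $\frac12-2\de$. Hence
\[
4\de\ge1-e^{-2(x-\rs)}\ge\frac{x-\rs}{x-\rs+1/2},
\]
and it remains to use $\rs>\frac34$.
\end{proof}

We write $\la=8\rs k$ and restrict $k$ to the range
\[
k\le k_0:=\frac{\rs}{8\rs-4}.
\]
Then $k<0.35$ and $\la<4$. After adding a constant to $N$, we have $N=G(x,a,b)$ on $\partial\Om$, where
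\[
G(x,a,b)=(x+b-4\rs k)^2-4xa+4\rs k\Big(\log a+\int_{\rs}^x\frac{ds}{\varrho(s)}\Big).
\]
Here $G_x=2(x+b-2a)-\la j(x)$, so $G$ is strictly convex in $x$. We compare $N$ with the function obtained by freezing $x$ at the value $\rs$:
\begin{equation}\label{Nstar}
N^*(\te)=G(\rs,a,b)=w^2-4\rs(a-k\log a),\qquad w=\rs+b-4\rs k .
\end{equation}
We also put
\begin{equation}\label{d}
d=\tfrac12G_x(\rs,a,b)=w-2(a-k)\ge b-2a+\frac\rs2\ge\frac\rs2-a .
\end{equation}
The first inequality is an equality when $k=k_0$.

\begin{lemma}\label{boundary}
Suppose that $F\ne F_*$ and $k\le k_0$. Then $\max N<\max N^*$. At every maximum point of $N^*$ we have $d\,(\rho-\rs)<0$.
\end{lemma}

\begin{proof}
If $c$ is constant, \eqref{c-boundary} and Lemma \ref{riccati} give $x=\rho=\rs$ and $b'=0$. Then $\Om=B_R$, and $F=F_*$ because the first Dirichlet eigenvalue of $\LL$ is simple. So Lemma \ref{interior} applies.

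Consider a maximum point of $N$. Write
\[
p=e^{2i\te}(p_1+ip_2),\qquad \Sigma c'=e^{2i\te}(A_1+iA_2).
\]
The matrix $\Sigma$ is diagonal in this frame. So $p_1$, $p_2$, $A_1$, $A_2$ have the signs of $G_x$, $-a'$, $x'+b'$, $x-\rs$ respectively. By \eqref{structure}, $\Sigma c_\nu=i\ka\,\Sigma c'$. The conditions $N'=0$ and $N_\nu>0$ become
\[
p_1A_1+p_2A_2=0,\qquad E:=p_2A_1-p_1A_2>0 .
\]
They imply $p_1E=-A_2|p|^2$ and $A_2E=-p_1(A_1^2+A_2^2)$. Therefore either $(x-\rs)G_x<0$, or else $x=\rs$ and $G_x=0$.

In the second case $p_2A_1>0$. Reversing $\te$ if necessary, we have $a'>0$ and $x'+b'<0$. Then $x'<0$ by \eqref{curve}. Also $d=0$, so $a\ge\rs/2$ by \eqref{d}. Differentiating $N'=G_x\,(x'+b')-4a'\de(x)$, we obtain
\[
N''=(x'+b')\Big(G_{xx}\,x'+2\big(\frac\rs a-2\big)a'\Big)-2a'x'>0 .
\]
This cannot happen at a maximum.

So $(x-\rs)G_x<0$, and convexity in $x$ gives $N<N^*$ at this point. This proves the first assertion. At a maximum point of $N^*$ we now have $G(x,a,b)<G(\rs,a,b)$. By convexity again, $d\,(x-\rs)<0$.
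\end{proof}

\section{Uniqueness of Profiles with Large Measure}\label{s-uniqueness}
We now turn Lemma \ref{boundary} into information on the shape of $\Om$. Let $M=\max N^*$ and define
\[
g(a)=4(a-k)^2-4\rs(a-k\log a),\qquad
\bar w(a)=\big(M+4\rs(a-k\log a)\big)^{1/2}.
\]
For $a>k$, the inequality $\bar w(a)>2(a-k)$ is equivalent to $g(a)<M$. Also
\begin{equation}\label{derivatives}
\frac{dg}{da}=4(a-k)\Big(2-\frac\rs a\Big),\qquad a\,\frac{d\bar w}{da}=\frac{2\rs(a-k)}{\bar w}.
\end{equation}
In particular $g$ increases to infinity on $[\rs/2,\infty)$.

\begin{lemma}\label{sign}
Suppose that $F\ne F_*$ and $k\le k_0$. At every maximum point of $N^*$ we have $d>0$ and $a>k$.
\end{lemma}

\begin{proof}
We first show that a maximum point with $d>0$ satisfies
\begin{equation}\label{sheet}
2(a-k)<w\le4\rs(a-k).
\end{equation}
The first inequality is $d>0$. By Lemma \ref{boundary}, $\rho<\rs$. By \eqref{curve},
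\[
(N^*)'=\frac{2a'}a\big(\rho w-2\rs(a-k)\big).
\]
If $a'\neq0$, the last factor vanishes. If $a'=0$ and $a<\frac12$, then $a''=2(\rho-a)>0$, so that factor is non-positive. In both cases $\rho w\le2\rs(a-k)<\rs w$. Hence $w>0$, and \eqref{sheet} follows from $\rho\ge\frac12$. If $a'=0$ and $a\ge\frac12$, then $b=a$ and $w-4\rs(a-k)=\rs+a-4\rs a<0$. This proves \eqref{sheet}. It implies $a>k$ and $w>0$. Since $b\ge a$, it also implies $a>\frac14$.

For very negative $k$ we have $d>0$ on all of $\partial\Om$. Suppose that the lemma fails. Take the least $k$ for which $N^*$ has a maximum point $\te_-$ with $d\le0$. Let $\te_+$ be a limit of maximum points for parameters increasing to $k$. By Lemma \ref{boundary}, $d(\te_-)<0<d(\te_+)$. Up to an additive constant, $N^*$ is an affine function of $k$ with slope $8\rs(\frac12\log a-b)$. Consequently
\begin{equation}\label{order}
\tfrac12\log a_+-w_+\le\tfrac12\log a_--w_- ,
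\end{equation}
where the subscripts indicate values at $\te_\pm$.

By \eqref{d}, $a_->\rs/2$, and so $w_->\rs(\frac32-4k)>0$. Thus $w_\pm=\bar w(a_\pm)$ and $g(a_+)<M<g(a_-)$. This forces $a_+<a_-$.

By \eqref{sheet}, $\bar w\le4\rs(a-k)$ at $a_+$. Wherever equality holds with $a\ge a_+$, \eqref{derivatives} gives $d\bar w/da=1/(2a)<4\rs$. So the inequality is strict for $a>a_+$, and there $d\bar w/da>1/(2a)$. Integrating from $a_+$ to $a_-$ contradicts \eqref{order}.
\end{proof}

\begin{lemma}\label{large}
A compact profile with $\ga(\Om)\ge0.79$ is equal to $F_*$.
\end{lemma}

\begin{proof}
Suppose that $F\ne F_*$ and fix $k=k_0$. We shall verify the hypothesis of Lemma \ref{center}.

\emph{Step 1: a family of barriers.} Let $a_0\ge\rs/2$. For $0<a\le a_0$ put
\[
u=1-\frac a{a_0},\qquad \bar x=\frac{\rs-u/4}{1-u},\qquad S(a)=2a_0-\frac\rs2-u\bar x .
\]
Then
\[
a\,\frac{dS}{da}=\bar\rho:=\bar x-\frac u4=\frac{8\rs-4u+2u^2}{8(1-u)}\ge\rs .
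\]
Since $u=(\bar x-\rs)/(\bar x-\frac14)$, Lemma \ref{riccati} says that $\varrho(\bar x)\le\bar\rho$.

The function $a(S(a)-a)$ is a concave quadratic polynomial, negative at $0$ and non-negative at $a_0$. Let $a_1=a_1(a_0)$ be its first zero. In terms of the value of $u$ at that zero,
\begin{equation}\label{a1}
a_1=\frac\rs2-\frac{u^2}{4(1+u)} .
\end{equation}
So $a_1$ depends continuously on $a_0$, equals $\rs/2$ for $a_0=\rs/2$, and tends to $\rs/2-1/8$ as $a_0\to\infty$.

We claim that
\begin{equation}\label{claim}
\text{if $M\le g(a_0)$ and $\min_{\partial\Om}a\ge a_1$, then $b\le S(a)$ wherever $a\le a_0$.}
\end{equation}
From $\bar x+S-4\rs k=2(a_0-k)-u/4$ we compute
\[
G(\bar x,a,S(a))-g(a_0)=\frac{u^2}{16}+k\Big[u+4\rs\log(1-u)+4\rs\int_{\rs}^{\bar x}\frac{ds}{\varrho(s)}\Big].
\]
The bracket vanishes at $u=0$. Its derivative in $u$ is at least
\[
1-\frac{4\rs}{1-u}+\frac{4\rs(\rs-1/4)}{(1-u)^2\bar\rho}=1-\frac\rs{\bar\rho}\ge0 .
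\]
Hence $G(\bar x,a,S(a))\ge M$.

Consider a point of $\partial\Om$ with $a<a_0$ and $b=S(a)$. There $G(\rs,a,b)\le M$, and $G(x,a,b)<M$ by Lemma \ref{boundary}. Convexity gives $x<\bar x$, so $\rho<\bar\rho$. On a maximal arc where $a'\ne0$ we may regard $b$ as a function of $a$, with $a\,db/da=\rho$. At the lower end of the arc, $b=a\le S(a)$. We have just seen that $b-S$ has negative derivative at each of its zeros with $a<a_0$. This proves \eqref{claim}.

\emph{Step 2: there is an $a_0$ with $M\le g(a_0)$ and $\min a\le a_1$.} Let $(a_+,b_+)$ correspond to a maximum point of $N^*$. By Lemma \ref{sign}, $a_+>k$ and $g(a_+)<M$. If $M\le g(\rs/2)$, then $a_+<\rs/2$ and we take $a_0=\rs/2$.

Otherwise define $a_0>\rs/2$ by $g(a_0)=M$. By \eqref{derivatives}, $a_+<a_0$ and $g<M$ on $[a_+,a_0)$. On that interval $a\,d\bar w/da<\rs\le a\,dS/da$. In the $(a,b)$-plane, the curves $w=\bar w(a)$ and $b=S(a)$ meet at $a=a_0$. Therefore $b_+>S(a_+)$, and \eqref{claim} shows that $\min a<a_1$.

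\emph{Step 3: a parabola containing $\Om$.} Let $l=\min v$, and rotate so that $v(0)=l$. If $\min a\le\rs/2-1/8$, then $l<1.48$ and Lemma \ref{center} applies with $\varphi=l$. Otherwise increase $a_0$ until $a_1=\min a=l^2/8$. The inequality $M\le g(a_0)$ is preserved. From now on $u$ and $\bar\rho$ denote the values at $a_1$. Put $K=\bar\rho/a_1-1$, so that $K\ge1$.

Where $a\le a_0$, \eqref{claim} and concavity give $a(b-a)\le Ka_1(a-a_1)$. Thus
\[
v'^2\le Kl^2(v^2-l^2)/v^2\le2Kl(v-l).
\]
Where $a\ge a_0$ we have $N^*\le g(a)$. So $d\le0$, that is $b\le2a-\rs/2$, and this gives $v'^2\le v^2-l^2$. In both cases $v'^2\le2Kl(v-l)+(v-l)^2$. Integrating, for $|\te|<\pi/2$,
\[
v\le l+Kl(\cosh\te-1)\le l\cos\te+(K+1)\,l\,\frac{\sin^2\te}{2\cos\te}.
\]
The last step uses $\cos\te+\sec\te\ge2$ and $2(\cosh\te-1)\le\sec\te-\cos\te$. The latter holds term by term in the Taylor series. The right-hand side is the support function of a parabola. We conclude that
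\[
\Om\subset\{y_1\le\varphi(y_2)\},\qquad \varphi(y_2)=l-\frac{y_2^2}{2r},\qquad r=(K+1)l=\frac{8\bar\rho}l .
\]

\emph{Step 4: the mean of $\varphi^+$.} By \eqref{radius}, \eqref{a1} and $2\sqrt3\,l\le l^2+3$,
\[
\int\varphi\,d\ga_1=l\Big(1-\frac1{8\bar\rho}\Big)
\le\frac1{2\sqrt3}\cdot\frac{6.17+6.17u-2u^2}{1+u}\cdot\frac{5.34-3u+2u^2}{6.34-4u+2u^2}.
\]
This is less than $5.25/(2\sqrt3)<1.516$, because
\begin{multline*}
5.25(1+u)(6.34-4u+2u^2)-(6.17+6.17u-2u^2)(5.34-3u+2u^2)\\
=(2u^2-1.96u+0.4)^2+(0.9084u^2-0.5848u+0.1772)
\end{multline*}
and the last quadratic has no real root. Next, $rl=8\bar\rho>6.25$ and $r>3.5$. With $\phi$ the standard normal density,
\[
\int\varphi^-d\ga_1\le\frac2{3.5}\int_{2.5}^\infty\frac X{2.5}(X^2-6.25)\phi(X)\,dX=\frac{4\phi(2.5)}{8.75}<0.009 .
\]
Hence $\int\varphi^+d\ga_1<1.525$, and Lemma \ref{center} gives $\ga(\Om)<0.79$.
\end{proof}

\section{Exclusion of the Strip}\label{s-strip}
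We return to the rescaled solution $F(\y,\tau)$. The idea of this section is that near a strip the eigenvalue ratio of $h$ improves on average, at a definite rate.

\begin{lemma}\label{strip}
The limits in Lemma \ref{blowup} cannot all be strips.
\end{lemma}

\begin{proof}
Assume that they are.

\emph{Step 1: a differential inequality.} We use the notation of the proof of Lemma \ref{strict}, and put $Y=1/J$ and $L=D\log W$. From \eqref{J},
\[
\PP Y=-2\Big(\frac1{m^3}+\frac1{(1-m)^3}\Big)\sum_im_i^2-2Y^2\sum_i\omega_i^2\le-\Gamma_1-\Gamma_2,
\]
where
\[
\Gamma_1=\frac{2m_1^2}{m^3}+2Y^2\omega_2^2,\qquad \Gamma_2=\frac{2m_2^2}{m^3}+2Y^2\omega_1^2 .
\]
The identity $\divg h=DW$ reads $mL_1=\omega_2-m_1$ and $(1-m)L_2=\omega_1+m_2$. By the Cauchy--Schwarz inequality,
\[
L_1^2\le\tfrac12\Gamma_1,\qquad L_2^2\le2m^2\Gamma_2 .
\]
We also have $\PP\log W=-\frac12-|L|^2$ and $\PP|\y|^2\ge-4+\frac12|\y|^2-8|L|^2$. So the function
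\[
Z=Y-\tfrac65\log W-\tfrac1{100}|\y|^2
\]
satisfies $\PP Z\le0.64-E$, where
\[
E=0.36\,\Gamma_1+(1-2.56\,m^2)\,\Gamma_2+\tfrac1{200}|\y|^2\ge0 .
\]
On the free-boundary, \eqref{J-boundary} gives
\[
Y_\nu=\frac{1-2\mu}{(1-\mu)^3}\,\ka_0\le\frac{32}{27}\,\ka_0 .
\]
Since $(\log W)_\nu=\ka_0$ and $\y\cdot\nu\ge0$, we have $Z_\nu\le0$.

\emph{Step 2: averaging.} Fix $\tau_0$ and let $\tau_1$ be large. Solve the adjoint of the Neumann problem for $\PP$ backwards from $\tau_1$, starting from a fixed smooth probability density supported near the origin. This gives probability densities $\psi(\cdot,\tau)$ on $\widetilde\Om_\tau$ such that, for all smooth $\chi$,
\[
\frac d{d\tau}\int_{\widetilde\Om_\tau}\chi\psi=\int_{\widetilde\Om_\tau}(\PP\chi)\psi+\int_{\partial\widetilde\Om_\tau}\chi_\nu\psi .
\]
Take $\chi=Z$. Since $Z$ is bounded below near the origin,
\[
\int_{\tau_0}^{\tau_1}\!\!\int E\psi\le0.64(\tau_1-\tau_0)+C
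\]
with $C$ independent of $\tau_1$.

Fix $\Lambda>0$. For large $\tau_1$ there is an interval of length $\Lambda$ in $[\sqrt{\tau_1},\tau_1-1]$ on which the mean of $\int E\psi$ is at most $0.65$. In the last hundredth of this interval there is a time at which $\int|\y|^2\psi\le13000$. In the first $98$ hundredths there is a time at which $\int E\psi\le0.67$.

Let $\tau_1\to\infty$. On these intervals $F$ converges, after rotations, to the strip. By local parabolic estimates, $\psi$ subconverges to a non-negative solution of the adjoint problem there. On the strip that problem separates into a regular Neumann problem in $y_1$ and the Ornstein--Uhlenbeck equation in $y_2$. Its invariant density is
\[
\psi_\infty\,d\y=J_+^{-1}e^{y_1^2/4}\,dy_1\,d\ga_1(y_2),\qquad J_\pm=\int_{-R_1}^{R_1}e^{\pm s^2/4}\,ds .
\]
Its heat kernel converges to $\psi_\infty$ for large times, locally uniformly in both variables. The two times chosen above are at least $\Lambda/100$ apart, and the moment bound does not depend on $\Lambda$. We let $\Lambda\to\infty$ and take a diagonal sequence. This gives times $\tau_j\to\infty$ and densities $\psi_j$ with
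\begin{equation}\label{small}
\int E(\cdot,\tau_j)\,\psi_j\le0.67,\qquad \liminf\psi_j\ge\psi_\infty\ \text{ locally uniformly.}
\end{equation}

\emph{Step 3: a lower bound.} We work at the times $\tau_j$, and fix $K>0$. On compact sets $m\to0$, and the leading eigenvector $(\cos\beta,\sin\beta)$ of $h$ converges smoothly to $(1,0)$. By \eqref{bc1} it is normal to the free-boundary. Choose coordinates $(s,\sigma)\in[-R_1,R_1]\times[-K,K]$, converging smoothly to $(y_1,y_2)$, in which its integral curves are the lines $\sigma=$ const and the free-boundary is $s=\pm R_1$.

By \eqref{small}, $D(m^{-1/2})$ is bounded in $L^2$ on this rectangle. By the Poincar\'e inequality there are constants $\ep_j\to0$ with $(\ep_j/m)^{1/2}\to1$ in $H^1$. Along a subsequence, for almost every $\sigma$, we have $m/\ep_j\to1$ uniformly in $s$.

Let $B(\sigma)=\beta(R_1,\sigma)-\beta(-R_1,\sigma)$. Its derivative is $1+o(1)$ times the sum of the curvatures at the two ends of the curve. Each curvature equals $mW$, and $W\to R_1/2$ there. So $B$ is increasing. Let $\sigma_0$ be a limit of minimum points of $|B|$. By Fatou's lemma,
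\[
\liminf|B(\sigma)|/\ep_j\ge R_1|\sigma-\sigma_0| .
\]
Since $\omega_1=(1+o(1))\beta_s$, we have $E\ge(2-o(1))\beta_s^2/m^2$. Moreover $\int\beta_s^2e^{s^2/4}ds\ge B^2/J_-$. Another use of Fatou's lemma gives
\[
0.67\ge\frac{2R_1^2}{J_+J_-}\int_{-K}^K(\sigma-\sigma_0)^2d\ga_1\ge\frac{2R_1^2}{J_+J_-}\int_{-K}^K\sigma^2\,d\ga_1 .
\]
As $K\to\infty$ the last integral tends to $2$. Since $R_1<2$,
\[
\sqrt{J_+J_-}\le\tfrac12\big(e^{-1/2}J_++e^{1/2}J_-\big)\le2R_1\cosh\tfrac12 .
\]
Thus $0.67\ge(\cosh\frac12)^{-2}>0.78$, a contradiction.
\end{proof}

\section{Stability of the Radial Solution}\label{s-stability}
We call a concave solution \emph{round} if it satisfies the conclusion of Theorem \ref{main}. The stability of $F_*$ is due to Brauner, Hulshof and Lunardi \cite{BHL}. We include a short proof of the version that we need.

\begin{lemma}\label{stability}
There is a $\de_0>0$ with the following property. Suppose that at some time the transform of a concave solution satisfies
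\begin{equation}\label{close}
|V-\la V_*-\x_1\cdot\xi|\le\de\la V_*\quad\text{on }B_1,
\end{equation}
for some $\la>0$, $\x_1\in\R^2$ and $\de\le\de_0$. Then the solution is round.
\end{lemma}

\begin{proof}
In the variable $\y$ given by $\xi=-DF_*(\y)$, the linearization of the rescaled problem \eqref{legendre} at $V_*$ is
\begin{equation}\label{linear}
\phi_\tau=\LL\phi+\tfrac12\phi\ \text{ in }B_R,\qquad R\phi_\nu=\big(\tfrac12R^2-1\big)\phi\ \text{ on }\partial B_R .
\end{equation}
This problem is self-adjoint. Consider an eigenfunction $q(r)e^{i\ell\te}$, where $\ell\ge0$ and $(r,\te)$ are polar coordinates. If $q$ has a zero in $(0,R)$, the eigenvalue is negative, because the top Dirichlet eigenvalue of $\LL+\frac12$ on $B_R$ is $0$. So let $q>0$.

For $\ell=0$ and $\ell=1$ we obtain the functions $V_*$ and $\xi_1,\xi_2$. For $\ell\ge2$ the eigenvalue is negative, since $q_0=r^2+r^4/24$ is a strict supersolution of the radial problem. Indeed,
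\[
(\LL+\tfrac12)(q_0e^{2i\te})=-\tfrac1{16}r^4e^{2i\te},\qquad Rq_0'(R)/q_0(R)>2.4>\tfrac12R^2-1 .
\]
Thus solutions of \eqref{linear} decay exponentially modulo the span of $V_*,\xi_1,\xi_2$.

Normalize \eqref{close} so that $\la=1$, $\x_1=0$ and $t=0$. By Lemma \ref{comparison}, $V$ lies between the two solutions $\sqrt{(1\pm\de)^2-t}\,V_*$. Let $\widetilde V=V/\sqrt{1-t}$ and $\tau=-\log(1-t)$, and fix a large $\Lambda$. As $\de\to0$, Lemma \ref{regularity} shows that $\widetilde V\to V_*$ smoothly for $\frac12\le\tau\le\Lambda$. The quotient $(\widetilde V-V_*)/\de$ is bounded by $Ce^\tau$. By Schauder estimates it subconverges on $[1,\Lambda]$ to a solution of \eqref{linear}.

Hence, if $\Lambda$ is large and then $\de_0$ is small, \eqref{close} holds at $\tau=\Lambda$ with $\de/2$ in place of $\de$, with $\la=e^{-\Lambda/2}(1+O(\de))$ and with $\x_1=O(\de)$. We iterate this, obtaining times $t_i$ and scales $\la_i$. At the $i$-th step the center moves by $O(2^{-i}\la_i)$, and the predicted vanishing time $t_i+\la_i^2$ moves by $O(2^{-i}\la_i^2)$. Both converge, to $\x_0$ and $T$. So
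\[
\frac{V-\x_0\cdot\xi}{\sqrt{T-t}}-V_*=O(2^{-i})\qquad\text{for }t_i\le t\le t_{i+1}.
\]
Lemma \ref{regularity} and interpolation give the convergence of all derivatives.
\end{proof}

\section{Vanishing at a Round Point}\label{s-round}
\begin{proof}[Proof of Theorem \ref{main}]
By starting at a positive time, we may assume that $f_0$ is smooth with $D^2f_0<0$. We may also assume $0\in\Om_0$, so that the transform $V_0$ of $f_0$ is positive. For $0\le\ep\le1$, let $f^\ep$ be the concave solution whose initial transform is
\[
V_0^\ep=(1-\ep)V_*+\ep V_0 .
\]
This is admissible because the boundary condition in \eqref{legendre} is linear. By Lemma \ref{comparison}, for $\ep'$ near $\ep$ the transform $V^{\ep'}$ lies between two dilations $\la V^\ep(\xi,t/\la^2)$ with $\la$ near $1$. So the vanishing time $T^\ep$ is continuous in $\ep$, and so is $V^\ep(\cdot,t)$ in the uniform norm for $t<T^\ep$.

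Let $\mathcal R$ be the set of those $\ep$ for which $f^\ep$ is round. It contains $0$, and it is open by Lemma \ref{stability}. We show that it is closed.

Let $\ep_j\in\mathcal R$ converge to $\ep$. Along a subsequence, the vanishing points of $f^{\ep_j}$ converge to a point $\x_0\in\bigcap_t\closure{\Om^\ep_t}$. By \eqref{weiss}, the energy of $f^{\ep_j}$ about its vanishing point is at least $\ga(B_R)$ at all times. At a fixed time $t<T^\ep$ the convex sets and the concave functions converge, so the gradients converge almost everywhere. Hence the energy of $f^\ep$ about $\x_0$ is also at least $\ga(B_R)$ at all times.

By Lemma \ref{blowup} and \eqref{radius}, every blow-up limit of $f^\ep$ at $\x_0$ has $\ga(\Om)>0.79$. By Lemmas \ref{noncompact} and \ref{large}, each is a strip or $F_*$. By Lemma \ref{strip}, at least one is $F_*$. Lemma \ref{stability} now gives $\ep\in\mathcal R$.

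So $\mathcal R=[0,1]$, and $f=f^1$ is round.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigidity}]
We first show that $F$ is concave, by the classical argument of Rad\'o and Kneser for harmonic maps. For a unit vector $\omega$, the function $\phi=\xi\cdot\omega$ satisfies $\LL\phi=0$ and equals $\nu\cdot\omega$ on $\partial\Om$. Since $\Om$ is convex, each of the sets $\{\phi>s\}$ and $\{\phi<s\}$ meets $\partial\Om$ in a connected set. By the Maximum Principle both sets are connected.

Around an interior critical point of $\phi$ with value $s$, these two sets would alternate at least twice. The Jordan curve theorem forbids this. Hence $h\omega\ne0$ for all $\omega$, that is $\det h\ne0$ in $\Om$. As $h\ge0$ at the maximum point of $F$, we have $h>0$ in $\Om$.

Thus $\sqrt{1-t}\,F(\x/\sqrt{1-t})$ is a concave solution which shrinks to the origin. Its rescaling equals $F$ at all times, so Theorem \ref{main} gives $F=F_*$.
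\end{proof}

\end{document}
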